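# Hecke eigensheaves, Langlands parameters and Chow motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every reductive group, a simple automorphic sheaf on the stack of bundles over a complex projective curve is of geometric origin if and only if its Langlands parameter is. The geometric Langlands equivalence therefore restricts to objects of geometric origin. For groups with a faithful minuscule dual representation, we also construct relative Chow motives whose realizations consist of Hecke eigensheaves only. No standard conjecture is assumed.

## 1. Introduction

Orlov [Or] conjectured that derived-equivalent smooth projective varieties have isomorphic rational Chow motives. Fu and Vial asked for a multiplicative version for hyper-Kähler varieties; see [MSY] for recent progress. In [FV] they showed that a Fourier–Mukai equivalence between the Kuznetsov components of two cubic fourfolds yields an isomorphism of their Chow motives. The principle behind these statements is that a Fourier–Mukai transform should respect motives.

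Here we establish a form of this principle for the geometric Langlands equivalence. We make no progress on the conjectures of Orlov and of Fu–Vial themselves.

Let $C$ be a smooth connected complex projective curve of genus $g$, let $G$ be a connected reductive group, and let $\check G$ be its dual. Local systems on $C$ generate a 2-Calabi–Yau category, like the Kuznetsov component of a cubic fourfold. The Langlands equivalence [GLC] is a non-abelian Fourier–Mukai transform from sheaves on the stack $\mathrm{LS}$ of $\check G$-local systems to $\mathcal D$-modules on $\mathrm{Bun}_G$. It takes points to Hecke eigensheaves. One asks whether it takes the points that come from motives to sheaves that come from motives. The method of [FV] is not available, since the kernel has no Mukai vector on a projective variety.

By an *automorphic sheaf* we mean a simple holonomic $\mathcal D$-module on $\mathrm{Bun}_G$ with nilpotent singular support. It has a *parameter*, which is a semisimple $\check G$-local system $\sigma$; see §3.2. For a representation $V$ of $\check G$, we write $V_\sigma$ for the associated local system. Our first main result is the following.

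**Theorem 1.** *Assume that $g\geq 2$. Let $V$ be a faithful minuscule representation of $\check G$, and let $\mathcal F$ be an automorphic sheaf with parameter $\sigma$. Assume that $V_\sigma$ is irreducible and is the realization of a relative Chow motive over $C$.*

*Let $S\to \mathrm{Bun}_G$ be a smooth morphism, with $S$ a connected quasi-projective variety. Then there is a relative Chow motive over $S$ whose realization is a finite sum*
$$\bigoplus_i \mathcal F_i|_S\,[n_i],$$
*where $\mathcal F_1=\mathcal F$ and each $\mathcal F_i$ is an automorphic sheaf whose parameter $\tau_i$ satisfies $V_{\tau_i}\simeq V_\sigma$.*

**Corollary 1.** *In Theorem 1, assume in addition one of the following:*

1. *$\check G$ is $\mathrm{GL}_n$, $\mathrm{SL}_n$ or $\mathrm{Sp}_{2n}$, and $V$ is the standard representation;*
2. *$\check G$ is simply connected of type $B_n$, $E_6$ or $E_7$, and $\sigma$ is Zariski dense.*

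*Then $\mathrm{Aut}_\sigma|_S\otimes M$ is the realization of a relative Chow motive over $S$, where $\mathrm{Aut}_\sigma$ is the Hecke eigensheaf of $\sigma$ and $M$ is a non-zero finite-dimensional graded vector space.*

For instance, this applies to the eigensheaf on $\mathrm{Bun}_{\mathrm{SO}_{2n+1}}$ attached to a polarized abelian scheme over $C$ of relative dimension $n$ with absolutely irreducible monodromy. Theorem 1 also applies to pencils of cubic fourfolds; see Remark 6.2.

If one does not require the projectors to be algebraic, there is a complete answer, for all groups and all parameters. The three properties below are defined in §2.2.

**Theorem 2.** *Let $G$ be any connected reductive group, and let $\mathcal F$ be an automorphic sheaf with parameter $\sigma$.*

1. *$\mathcal F$ is of geometric origin if and only if every $V_\sigma$ is of geometric origin.*
2. *$\mathcal F$ is of Hodge origin if and only if every $V_\sigma$ underlies a polarizable complex variation of Hodge structure.*
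3. *$\mathcal F$ is integral if and only if every $V_\sigma$ is integral.*

**Corollary 2.** *Consider the complexes on $\mathrm{Bun}_G$ with nilpotent singular support whose constituents are all of geometric origin. The Langlands equivalence identifies the category of such complexes with*
$$\bigoplus_{\sigma\ \text{of geometric origin}}\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{LS})_{Z_\sigma}.$$
*Here $Z_\sigma$ is the locus of local systems with semisimplification $\sigma$.*

Theorem 2 is proved by showing that each of $\mathcal F$ and $\sigma$ is obtained from the other by finitely many explicit operations (Theorems 4.2 and 5.1). The main point is that a Schur functor, applied to a relative Ext-complex, cuts $Z_\sigma$ out of $\mathrm{LS}$, up to finitely many other components. On the automorphic side, this Schur functor becomes a Young symmetrizer acting on an iterated Hecke correspondence. In §6 we lift that symmetrizer to an algebraic cycle, which gives Theorem 1.

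The closest earlier work is the following.

- For $\mathrm{GL}_n$ and irreducible $\sigma$, the construction of Drinfeld, Laumon and Frenkel–Gaitsgory–Vilonen [Dr, La, FGV, Ga04] already produces the eigensheaf from $\sigma$ by geometric operations. Our Schur functors extend the averaging functors of [FGV]. Computing the latter on the spectral side is an idea of Gaitsgory.
- Cutting out a point by means of an Ext-complex is in the spirit of Markman's formula for the diagonal of a moduli space of sheaves on a K3 surface [Ma].
- In [AGKRRV], Beilinson's spectral projector is used to prove that automorphic sheaves have regular singularities. That argument is the model for passing from $\sigma$ to $\mathcal F$ in Theorem 2, and should give another route to that implication. The projector is an infinite colimit, so it does not produce a Chow motive.
- Færgeman [Fæ] proved that irreducible rigid local systems on curves, with quasi-unipotent local monodromy and finite-order abelianization, are motivic. He did so by showing that their eigensheaves are. The idea of reading the parameter off the Hecke functors is used there.
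- A motivic approach to the Hecke functors is developed by Richarz–Scholbach [RS].

We are not aware of a reference for Theorem 1 beyond type $A$, or for Theorem 2 in this generality. We treat only the unramified case. We do not remove the multiplicity space $M$, and we do not prove that the Hecke isomorphisms are algebraic.

**Conventions.** Varieties, coefficients and motives are over $\mathbb C$. We write $\mathrm D(\mathcal Y)$ for the cocomplete dg category of $\mathcal D$-modules on a stack $\mathcal Y$; see [DG]. An object is *holonomic* if it has bounded holonomic cohomology on every smooth chart of finite type. For $S\to\mathcal Y$ smooth, $\mathcal K|_S$ is the t-exact pull-back.

Local systems on $C$ are identified with flat bundles and with representations of $\pi:=\pi_1(C)$. Overall shifts and Tate twists play no role and are suppressed.

## 2. $\mathcal D$-modules and motives

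### 2.1. Constituents

An object of $\mathrm D(\mathcal Y)$ is *ind-holonomic* if, on every quasi-compact open substack, its cohomology modules are unions of holonomic submodules. Its *constituents* are the simple holonomic subquotients of its cohomology modules.

**Lemma 2.1.** *Let $\mathcal Y$ be a variety or $\mathrm{Bun}_G$, and let $\mathcal K\in\mathrm D(\mathcal Y)$ be ind-holonomic.*

1. *Let $j:\mathcal U\to\mathcal Y$ be a quasi-compact open substack. If $\mathcal F_0$ is a constituent of $j^*\mathcal K$, then $j_{!*}\mathcal F_0$ is a constituent of $\mathcal K$. In particular, $\mathcal K$ has a constituent if it is non-zero.*
2. *If $\mathcal K$ lies in the localizing subcategory generated by holonomic objects $\mathcal K_a$, then every constituent of $\mathcal K$ is a constituent of some $\mathcal K_a$.*

*Proof.* (1) Write $\mathcal F_0$ as a quotient of a holonomic submodule $B\subset j^*H^i\mathcal K$. Let $\widetilde B$ be the image of $H^0j_!B\to H^i\mathcal K$. Then $j^*\widetilde B=B$, and the adjoint map $\widetilde B\to H^0j_*\mathcal F_0$ has image $j_{!*}\mathcal F_0$.

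(2) A simple holonomic module is the intermediate extension of any of its non-zero open restrictions. By (1), we may therefore work on a quasi-compact open substack, where the category of $\mathcal D$-modules is locally noetherian.

Consider the unions of holonomic modules whose constituents all occur in the $\mathcal K_a$. They form a Serre subcategory closed under direct sums. The complexes with cohomology in it form a localizing subcategory, which contains the $\mathcal K_a$. ∎

### 2.2. Stable classes

**Definition 2.2.** A *stable class* $\mathscr C$ assigns to each separated scheme of finite type a set of simple holonomic modules, non-empty for the point, subject to the following condition. Say that a holonomic complex *belongs to* $\mathscr C$ if all its constituents do. We require that belonging to $\mathscr C$ be preserved by $f_*$, $f^!$, $\boxtimes$ and Verdier duality $\mathbb D$.

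Belonging to $\mathscr C$ can be checked on a smooth cover $u$. To see this, reduce to a simple module $M$ and an étale cover; then $M$ embeds in $H^0u_*u^!M$.

A holonomic object on a stack belongs to $\mathscr C$ if it does so on smooth charts. This property is preserved by $f^!$ and $\otimes^!$. It is also preserved by $f_*$ and $f_!$ when $f$ is schematic, separated and of finite type. Intersection complexes with constant coefficients belong to every stable class.

We use three examples.

**Geometric origin.** This is the smallest stable class [BBD, 6.2.4].

**Hodge origin.** These are the constituents of complexifications of algebraic real mixed Hodge modules. Each of them is a direct summand of the complexification of a pure Hodge module, so stability follows from [Sa]. A semisimple local system on $C$ is of Hodge origin exactly when it underlies a polarizable complex variation [De87, 1.13].

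**Integral.** Call an irreducible local system integral if it is a direct summand of the complexification of a $\mathbb Z$-local system of finite rank. The class consists of the regular holonomic modules corresponding to $\mathrm{IC}(Y,L)$ with $L$ integral.

By Deligne's formula for $\mathrm{IC}$, each of these is a summand of $K\otimes\mathbb C$ for a constructible complex $K$ over $\mathbb Z$. The six operations commute with $\otimes\,\mathbb C$. For stability it therefore suffices to show that every constituent of such a $K\otimes\mathbb C$ is integral.

Suppose not, and choose a non-integral constituent $\mathrm{IC}(Y,L)$ with $\dim Y$ maximal. Work near a general point of $Y$. The constituents with larger support are integral, so their restrictions to $Y$ have only integral constituents. They cannot cancel $L$ in the long exact sequences for restriction to $Y$. Hence $L$ is a subquotient of $\mathcal H^i(K|_Y)\otimes\mathbb C$ for some $i$, and is integral. This is a contradiction.

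### 2.3. Relative Chow motives

Let $\mathrm{DM}(S)$ be the category of constructible motives over $S$ with complex coefficients [CD]. Betti realization and the Riemann–Hilbert correspondence give a functor $\mathrm{DM}(S)\to\mathrm D(S)$, compatible with the six operations [Ay].

We write $\omega$ for dualizing objects and set $A\otimes^!B=\Delta^!(A\boxtimes B)$. For proper morphisms $f:Y\to S$ and $f':Y'\to S$, base change gives
$$f_*\omega_Y\otimes^!f'_*\omega_{Y'}\simeq (Y\times_SY'\to S)_*\,\omega. \tag{1}$$

A *relative Chow motive* over $S$ is a direct summand of $f_*\omega_Y$, with $Y$ smooth and $f$ projective. If $Y$ and $Y'$ are smooth of dimension $d$ and projective over $S$, then
$$\mathrm{Hom}(f_*\omega_Y,f'_*\omega_{Y'})=\mathrm{CH}_d(Y\times_SY')_{\mathbb C}. \tag{2}$$
On this group, realization is the cycle class map to $H^{\mathrm{BM}}_{2d}(Y\times_SY')$; see [CH, Ji].

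## 3. The spectral action

### 3.1. Hecke functors

For a finite set $I$, let $\mathrm{Hk}_I$ classify points $(x_i)\in C^I$ together with two $G$-bundles identified away from the $x_i$. It has projections $p,q:\mathrm{Hk}_I\to\mathrm{Bun}_G$ and $s:\mathrm{Hk}_I\to C^I$.

A finite-dimensional representation $V$ of $\check G^I$ has a Satake kernel $\mathcal S_V$ on $\mathrm{Hk}_I$ [MV]. It is a sum of intersection complexes, and its support is projective over $\mathrm{Bun}_G\times C^I$. For $M\in\mathrm D(C^I)$, put
$$T_{V,M}(\mathcal K):=q_*\big(\mathcal S_V\otimes^!p^!\mathcal K\otimes^!s^!M\big).$$
If $M$ and $\mathcal K$ belong to a stable class, then so does $T_{V,M}(\mathcal K)$.

Let $\mathrm{LS}$ be the derived stack of de Rham $\check G$-local systems on $C$. It is quasi-smooth and of finite type. Let $\mathcal E_V$ be the tautological family of flat bundles on $C^I$ attached to $V$, and put
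$$R_{V,M}:=R\Gamma_{\mathrm{dR}}(C^I,\mathcal E_V\otimes M)\in\mathrm{QCoh}(\mathrm{LS}).$$

We fix a theta characteristic on $C$, which removes the half-twist of [GLC]. We use the following three results. The third is needed only for the corollaries.

**Theorem 3.1** (Gaitsgory [Ga15, §4.5]; see also [GLC, I]). *There is a continuous action $\star$ of $\mathrm{QCoh}(\mathrm{LS})$ on $\mathrm D(\mathrm{Bun}_G)$ with isomorphisms $T_{V,M}\simeq R_{V,M}\star(-)$. They are functorial in $V$ and $M$ and compatible with bijections of $I$.*

For a closed subset $Z\subset\mathrm{LS}$ with complementary open immersion $j$, let $\mathrm D_Z$ be the full subcategory of objects annihilated by $j_*\mathcal O$. It is stable under $\star$.

For a semisimple local system $\sigma$, let $Z_\sigma$ be the locus of local systems with semisimplification $\sigma$. Let $\mathrm D_{\mathrm{Nilp}}$ be the category of objects with singular support in the global nilpotent cone. This cone is Lagrangian [Gi], so these objects are ind-holonomic.

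**Theorem 3.2** ([AGKRRV, §§3, 4 and 14]). *Each $Z_\sigma$ is Zariski closed, and*
$$\mathrm D_{\mathrm{Nilp}}=\bigoplus_\sigma \mathrm D_\sigma,\qquad\text{where }\mathrm D_\sigma:=\mathrm D_{Z_\sigma}.$$

**Theorem 3.3** ([GLC]; see [GLC, I] and [FR] for the last assertion). *There is a $\mathrm{QCoh}(\mathrm{LS})$-linear equivalence*
$$\mathrm D(\mathrm{Bun}_G)\simeq\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{LS}).$$
*Suppose that $\sigma$ is irreducible and that its automorphism group is the center of $\check G$. Then the skyscraper at $\sigma$ corresponds to a Hecke eigensheaf $\mathrm{Aut}_\sigma$, whose restriction to each connected component of $\mathrm{Bun}_G$ is a simple holonomic module.*

### 3.2. Parameters

By Theorem 3.2, an automorphic sheaf lies in a unique $\mathrm D_\sigma$. We call $\sigma$ its parameter.

The category $\mathrm D_{\mathrm{Nilp}}$ is stable under truncation and subquotients, and so is each $\mathrm D_\sigma$. Indeed, let $\mathcal K\in\mathrm D_\sigma$, and let $A$ be the component of $\tau^{\leq0}\mathcal K$ in another summand. Then
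$$\mathrm{Hom}(A,\tau^{\leq 0}\mathcal K)=\mathrm{Hom}(A,\mathcal K)=0,$$
so $A=0$. Subobjects and quotients are treated in the same way. Thus the constituents of an object of $\mathrm D_\sigma$ are automorphic sheaves with parameter $\sigma$.

### 3.3. Two non-vanishing lemmas

For $x\in\mathrm{Bun}_G(\mathbb C)$, write $i_x$ for the corresponding morphism from a point.

**Lemma 3.4.** *If $\mathcal K\in\mathrm D_{\mathrm{Nilp}}$ is non-zero, then $i_x^!\mathcal K\neq0$ for some $x$.*

*Proof.* Pass to a smooth affine chart on which $\mathcal K$ is non-zero. There the nilpotent cone is a finite union of closures of conormal bundles of irreducible subvarieties $Y_a$. The union $Y$ of the supports of the $H^i\mathcal K$ is a union of some of the $Y_a$.

Choose a smooth point $x$ of $Y$ which lies on only one of the $Y_a$ contained in $Y$. Near $x$, Kashiwara's equivalence identifies $\mathcal K$ with a complex on $Y$ whose cohomology modules are unions of flat bundles, not all zero. These modules are $\mathcal O$-flat, so the derived fiber at $x$ is non-zero. ∎

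**Lemma 3.5.** *Let $\mathcal K\in\mathrm D_Z$ be non-zero. If $B\in\mathrm{QCoh}(\mathrm{LS})$ has non-zero fiber at every field-valued point of $Z$, then $B\star\mathcal K\neq0$.*

*Proof.* We first show that $\mathcal O$ lies in the localizing subcategory generated by the objects $\tau_*K$, where $\tau:\operatorname{Spec}K\to\mathrm{LS}$ runs over the field-valued points.

Let $a:\mathrm{LS}^{\square}\to\mathrm{LS}$ be the $\check G$-torsor of framings at a point of $C$. Since $\check G$ is reductive, $\mathcal O$ is a summand of $a_*\mathcal O$. The derived scheme $\mathrm{LS}^\square$ has bounded structure sheaf, and its classical truncation is quasi-projective [Si]. Its structure sheaf is therefore generated by residue fields, by [Ne, Theorem 2.8] and a finite affine cover. This proves the claim.

It follows that $\tau_*K\star\mathcal K\neq0$ for some $\tau$. This point lies in $Z$, since otherwise $\tau_*K\simeq\tau_*K\otimes j_*\mathcal O$. By the projection formula, $B\otimes\tau_*K$ is a non-empty direct sum of shifts of $\tau_*K$. Hence $\tau_*K\star(B\star\mathcal K)\neq0$. ∎

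### 3.4. Generators

Put $\delta_x:=i_{x!}\mathbb C$. This holonomic object corepresents $i_x^!$ and belongs to every stable class.

**Proposition 3.6.** *Let $P$ be a perfect complex on $\mathrm{LS}$ whose support $Z$ is a finite union of sets $Z_\tau$. Let $\mathcal F$ be an automorphic sheaf whose parameter lies in $Z$. Then $\mathcal F$ is a constituent of $P\star\delta_x$ for some $x$, provided that the objects $P\star\delta_x$ are holonomic.*

*Proof.* Since $P\otimes j_*\mathcal O=0$, the objects $P\star\delta_x$ lie in $\mathrm D_Z$. This category is a finite sum of categories $\mathrm D_\tau$, so it is contained in $\mathrm D_{\mathrm{Nilp}}$.

For $\mathcal K\in\mathrm D_Z$, adjunction gives
$$R\mathrm{Hom}(P\star\delta_x,\mathcal K)=i_x^!(P^\vee\star\mathcal K).$$
In particular, $P\star\delta_x$ is compact. If the right-hand side vanishes for all $x$, then $P^\vee\star\mathcal K=0$ by Lemma 3.4, and $\mathcal K=0$ by Lemma 3.5. So the $P\star\delta_x$ generate $\mathrm D_Z$, and we conclude by Lemma 2.1(2). ∎

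To verify the finiteness hypothesis, we use a theorem of Vinberg [Vi]. If $V$ is faithful, the morphism
$$\check G^n/\!\!/\check G\longrightarrow\mathrm{GL}(V)^n/\!\!/\mathrm{GL}(V)$$
is finite for every $n$. Closed orbits correspond to semisimple homomorphisms. Hence:

> $(*)$ For a faithful $V$, only finitely many semisimple $\tau$ have $V_\tau$ in a given isomorphism class.

## 4. From the parameter to the automorphic sheaf

Fix a semisimple $\sigma$ and a faithful representation $V$ of dimension $r$. Let $J\subset\mathbb C[\pi]$ be the annihilator of $V_\sigma$, and put
$$W:=\mathbb C[\pi]/J^r.$$
The ideal $J$ has finite codimension in a finitely generated algebra, so it is finitely generated as a left ideal. Hence $J/J^2$ is finite-dimensional, and so is $W$. We regard $W$ as a local system, of rank $w$. Its constituents are those of $V_\sigma$.

Let $u:U\to C$ be the complement of two points, and put
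$$M:=u_*u^*W^\vee,\qquad R:=R_{V,M},\qquad T:=T_{V,M}.$$
Let $\lambda$ be the rectangular partition with $r$ rows and $r+2grw$ columns, and let $N=r(r+2grw)$ be its size.

**Proposition 4.1.** *The complex $P:=\mathrm S_\lambda(R)$ is perfect. Its support is a finite union of sets $Z_\tau$, and it contains $Z_\sigma$.*

*Proof.* The Gysin triangle expresses $R$ in terms of the de Rham cohomology of $\mathcal E_V\otimes W^\vee$ on $C$ and its fibers at the two punctures. So $R$ is perfect, and hence so is $P$. The support of $P$ is then determined by its complex points.

The fiber of $R$ at a complex point $\tau$ is $R\Gamma(U,V_\tau\otimes W^\vee)$. It lies in degrees $0$ and $1$. Since $\chi(U)=-2g$, we have
$$h^0=\dim\{v\in V_\tau: J^rv=0\},\qquad h^1=h^0+2grw.$$

A Schur functor vanishes on a super vector space of dimension $a|b$ exactly when its diagram contains the box in row $a+1$ and column $b+1$ [De02, 1.9]. For our $\lambda$, this happens exactly when $h^0<r$.

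Therefore $\tau$ lies in the support of $P$ if and only if $J^rV_\tau=0$. As $V_\tau$ has length at most $r$, this means that every constituent of $V_\tau$ is a constituent of $V_\sigma$.

This condition holds for $\sigma$ and depends only on the semisimplification of $\tau$. It leaves finitely many possibilities for the semisimplification of $V_\tau$. We conclude by $(*)$. ∎

**Theorem 4.2.** *Every automorphic sheaf with parameter $\sigma$ is a constituent of $T^N(\delta_x)$ for some $x\in\mathrm{Bun}_G(\mathbb C)$.*

*Proof.* By Theorem 3.1, $P\star\delta_x$ is a direct summand of $R^{\otimes N}\star\delta_x\simeq T^N(\delta_x)$. In particular it is holonomic. Apply Propositions 3.6 and 4.1. ∎

## 5. From the automorphic sheaf to the parameter

### 5.1. Recovering the parameter

Let $\mathcal F$ be an automorphic sheaf with parameter $\sigma$. Let $V$ be any representation of $\check G$, of dimension $r$.

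For $y\in\mathrm{Bun}_G(\mathbb C)$, let $A_y$ be the direct image on $C$ of the $!$-restriction of $\mathcal S_V\otimes^!p^!\mathcal F$ to $q^{-1}(y)$. It is holonomic, and it belongs to every stable class to which $\mathcal F$ belongs. By base change,
$$i_y^!\,T_{V,M}(\mathcal F)\simeq R\Gamma_{\mathrm{dR}}(C,A_y\otimes^!M)\qquad\text{for all }M\in\mathrm D(C). \tag{3}$$

The sheaf $\mathcal F$ need not be an eigensheaf. Nevertheless, we have the following.

**Theorem 5.1.** *Every constituent $L$ of $V_\sigma$ is a constituent of $A_y$ for some $y$.*

*Proof.* Let $u:U\to C$ be as in §4. Let $E$ be the injective hull of $L^\vee|_U$ in the category of all $\mathcal D$-modules on the affine curve $U$. For a holonomic complex $A$ on $U$, we have
$$R\Gamma_{\mathrm{dR}}(U,A\otimes^!E)\simeq R\mathrm{Hom}(\mathbb DA,E). \tag{4}$$
The functor $\mathrm{Hom}(-,E)$ is exact. On holonomic modules, its dimension is the multiplicity of $L^\vee|_U$. So (4) is non-zero exactly when $L|_U$ is a constituent of $A$.

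We claim that $B:=R_{V,u_*E}$ has non-zero fiber at every field-valued point of $Z_\sigma$.

Let $J'$ be the annihilator of $V_\sigma^\vee$, and put $W'=\mathbb C[\pi]/J'^{\,r}$. Let $E_0\subset E$ be the sum of the images of all maps $W'|_U\to E$. These maps form a finite-dimensional space. So $E_0$ is a quotient of a finite sum of copies of $W'|_U$, and it is the restriction of a local system on $C$.

For $\tau\in Z_\sigma(\mathbb C)$, the local system $V_\tau^\vee$ has $L^\vee$ as a constituent. Hence there is a non-zero map $V_\tau^\vee|_U\to E$. Its image lies in $E_0$, because $V_\tau^\vee$ is a quotient of $W'^{\oplus r}$.

Thus the fibers of the perfect complex $R_{V,u_*E_0}$ have non-zero $H^0$ at all complex points of $Z_\sigma$. By semicontinuity, the same holds at all field-valued points. These spaces of horizontal sections embed in the $H^0$ of the fibers of $B$. This proves the claim.

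By Lemma 3.5, $B\star\mathcal F$ is a non-zero object of $\mathrm D_\sigma$. By Lemma 3.4, it has a non-zero stalk at some $y$. By (3) and (4), $L|_U$ is a constituent of $A_y|_U$. Lemma 2.1(1) finishes the proof. ∎

### 5.2. Proof of Theorem 2 and Corollary 2

We prove Theorem 2 for an arbitrary stable class $\mathscr C$.

Suppose that every $V_\sigma$ belongs to $\mathscr C$. Then so do the objects $W$ and $M$ of §4, and hence so does $T^N(\delta_x)$. By Theorem 4.2, $\mathcal F$ belongs to $\mathscr C$.

Conversely, suppose that $\mathcal F$ belongs to $\mathscr C$. Then so does every $A_y$. By Theorem 5.1, every $V_\sigma$ belongs to $\mathscr C$. Applying this to the three classes of §2.2 gives Theorem 2.

For Corollary 2, write $\mathcal K\in\mathrm D_{\mathrm{Nilp}}$ as $\bigoplus_\sigma\mathcal K_\sigma$. Each non-zero $\mathcal K_\sigma$ has a constituent, and all its constituents have parameter $\sigma$. By Theorem 2, the constituents of $\mathcal K$ are all of geometric origin exactly when $\mathcal K_\sigma=0$ for every $\sigma$ not of geometric origin. The equivalence of Theorem 3.3 is $\mathrm{QCoh}(\mathrm{LS})$-linear, so it identifies $\mathrm D_\sigma$ with $\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{LS})_{Z_\sigma}$. ∎

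## 6. Proof of Theorem 1

The objects of §4 are mixed. To obtain a Chow motive, we replace both the Ext-complex and the test object $\delta_x$ by pure ones. We keep the hypotheses of Theorem 1, and we may assume that $\mathcal F|_S\neq0$.

### 6.1. A pure averaging functor

Let $r=\dim V$, and now put
$$N:=(2g-2)r^2+1,\qquad R:=R_{V,V_\sigma^\vee},\qquad P:=\mathrm{Sym}^NR.$$

If $V_\tau\not\simeq V_\sigma$, then $R\Gamma(C,V_\tau\otimes V_\sigma^\vee)$ lies in degree $1$ and has dimension $N-1$. So the fiber of $P$ at $\tau$ vanishes. If $V_\tau\simeq V_\sigma$, then $H^0\neq0$, and the fiber of $P$ is non-zero.

The support of $P$ is therefore
$$Z=\{\tau:V_\tau\simeq V_\sigma\}.$$
Each such $\tau$ is irreducible, so $Z_\tau=\{\tau\}$. By $(*)$, the set $Z$ is finite. Proposition 3.6 provides a point $x$ such that $\mathcal F$ is a constituent of $P\star\delta_x$.

### 6.2. A pure test object

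Let $\overline H$ be the support of $\mathcal S_{V^{\boxtimes N}}$, base-changed along $q$ to $S$. It is projective over $S\times C^N$. The symmetric group $\mathfrak S_N$ acts on it, and the projections $p$ and $q$ are invariant.

Choose a quasi-compact open substack $j:\mathcal U\to\mathrm{Bun}_G$ containing $x$ and $p(\overline H)$. Write $\mathcal U=[Q/\Gamma]$, with $Q$ quasi-projective and $\Gamma$ a connected linear algebraic group [Wa].

The morphism $i_x$ corresponds to an orbit map $\Gamma\to Q$. By equivariant completion and resolution, this extends to an equivariant projective morphism $B\to Q$, where $B$ is smooth and $B\smallsetminus\Gamma$ is a simple normal crossing divisor. Let $B_I$ run over the intersections of its components, including $B_\emptyset=B$. Put
$$b:\mathcal B:=\coprod_I[B_I/\Gamma]\longrightarrow\mathcal U,\qquad \mathcal G:=j_*b_*\omega_{\mathcal B}.$$
Then $\delta_x|_{\mathcal U}$ is a finite iterated extension of shifts of direct summands of $b_*\omega_{\mathcal B}$.

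Let $\mathcal U_0$ be the image of $S$ in $\mathrm{Bun}_G$. The object $(P\star\mathcal K)|_{\mathcal U_0}$ depends only on $\mathcal K|_{\mathcal U}$. Consequently,
$$\mathcal F|_{\mathcal U_0}\ \text{ is a constituent of }\ (P\star\mathcal G)|_{\mathcal U_0}. \tag{5}$$

### 6.3. Lifting the symmetrizer

Let $H$ parametrize the chains of $N$ Hecke modifications, each of type the highest weight of $V$, which end at a bundle of the family $S$. This weight is minuscule, so $H$ is an iterated flag bundle over $S\times C^N$.

Reading the chains from the other end, and using that $S\to\mathrm{Bun}_G$ is smooth, we see that $H\to\mathcal U\times C^N$ is smooth.

Forgetting the intermediate bundles gives a projective morphism $m:H\to\overline H$. It is semismall over each point of $C^N$ [MV], and it is an isomorphism away from the diagonals. It is therefore a small resolution. Hence the motive $\mathbb K:=m_*\omega_H$ realizes to the intersection complex of $\overline H$, which is the pull-back of $\mathcal S_{V^{\boxtimes N}}$.

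**Lemma 6.1.** *The $\mathfrak S_N$-equivariant structure on the realization of $\mathbb K$ lifts uniquely to $\mathbb K$.*

*Proof.* For $\gamma\in\mathfrak S_N$, the motive $\gamma^*\mathbb K$ is that of another small resolution $H^\gamma\to\overline H$.

By smallness, $H^\gamma\times_{\overline H}H$ has dimension $d=\dim H$, and exactly one of its components has that dimension. The cycle class map from $\mathrm{CH}_d$ to $H^{\mathrm{BM}}_{2d}$ is then an isomorphism of lines.

By (2), realization is bijective on $\mathrm{Hom}(\gamma^*\mathbb K,\mathbb K)$. The equivariance isomorphisms therefore lift uniquely, and the lifts satisfy the cocycle condition. ∎

Transposing the projector that defines $V_\sigma$, we obtain a relative Chow motive $\mathbb W$ over $C$ which realizes to $V_\sigma^\vee$. It is a summand of the motive of a smooth variety $\mathcal X$, projective over $C$.

Let $b'$ be the base change of $b$ to $\overline H$, and put
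$$\mathbb M:=q_*\big(\mathbb K\otimes^!b'_*\omega\otimes^!s^!\,\mathbb W^{\boxtimes N}\big)\in\mathrm{DM}(S).$$
By (1), this is a direct summand of the motive over $S$ of
$$Y:=H\times_{\mathcal U\times C^N}(\mathcal B\times\mathcal X^N).$$
The scheme $Y$ is projective over $S$. It is smooth, because it is smooth over $\mathcal B\times\mathcal X^N$. Thus $\mathbb M$ is a relative Chow motive, and by Lemma 6.1 it carries an action of $\mathfrak S_N$.

By smooth base change and Theorem 3.1, the realization of $\mathbb M$ is $(R^{\otimes N}\star\mathcal G)|_S$. The action of $\mathfrak S_N$ realizes to the permutation action, possibly twisted by the sign character because of the shifts.

Take the image of the symmetrizer or of the antisymmetrizer accordingly. We obtain a relative Chow motive $\mathbb M'$ over $S$ with realization $(P\star\mathcal G)|_S$.

### 6.4. End of the proof

By the decomposition theorem [BBD], the realization of $\mathbb M'$ is a finite sum of shifts of simple modules. It is therefore a sum of shifts of the pull-backs of the constituents of $P\star\mathcal G$.

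Since $P\star\mathcal G$ lies in $\mathrm D_Z$, these constituents are automorphic sheaves with parameters in $Z$. By (5), $\mathcal F$ is among them. This proves Theorem 1. ∎

*Proof of Corollary 1.* We first check that $V_\tau\simeq V_\sigma$ implies $\tau\simeq\sigma$.

In case (1), Schur's lemma shows that an intertwiner can be rescaled so as to lie in $\check G$. In case (2), an intertwiner conjugates $\check G=\overline{\sigma(\pi)}$ into $\check G$. It thus induces an automorphism of $\check G$ that preserves $V$. For the listed types, such an automorphism is inner.

Next, $V$ is faithful and $V_\sigma$ is irreducible, so the automorphism group of $\sigma$ is the center.On the irreducible locus, $\mathrm{IndCoh}_{\mathrm{Nilp}}$ coincides with $\mathrm{QCoh}$. The skyscraper at $\sigma$ generates the objects supported at $\sigma$, so $\mathrm{Aut}_\sigma$ generates $\mathrm D_\sigma$.

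By Lemma 2.1(2) and Theorem 3.3, the automorphic sheaves with parameter $\sigma$ are the restrictions of $\mathrm{Aut}_\sigma$ to the connected components of $\mathrm{Bun}_G$. Since $S$ is connected, only one of them contributes in Theorem 1. ∎

**Remark 6.2.** Take a Lefschetz pencil of cubic fourfolds, and let $C\to\mathbb P^1$ be the double cover branched at the $192$ singular members. Primitive cohomology extends to an irreducible $\mathrm{SO}_{22}$-local system on $C$.

Blow up the nodes of the total space over $C$. In the resulting relative motive, the other summands are Tate, and they are split off by powers of the hyperplane class and of the exceptional divisors. What remains extends the family of motives $\mathfrak h^4_{\mathrm{prim}}$ of [FV]. Theorem 1 then applies with $G=\mathrm{SO}_{22}$.

## References

[AGKRRV] D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, *The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support*, arXiv:2010.01906.

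[Ay] J. Ayoub, *Note sur les opérations de Grothendieck et la réalisation de Betti*, J. Inst. Math. Jussieu **9** (2010).

[BBD] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque **100** (1982).

[CD] D.-C. Cisinski and F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

[CH] A. Corti and M. Hanamura, *Motivic decomposition and intersection Chow groups I*, Duke Math. J. **103** (2000).

[De87] P. Deligne, *Un théorème de finitude pour la monodromie*, in Discrete groups in geometry and analysis, Birkhäuser, 1987.

[De02] P. Deligne, *Catégories tensorielles*, Mosc. Math. J. **2** (2002).

[DG] V. Drinfeld and D. Gaitsgory, *On some finiteness questions for algebraic stacks*, Geom. Funct. Anal. **23** (2013).

[Dr] V. Drinfeld, *Two-dimensional ℓ-adic representations of the fundamental group of a curve over a finite field and automorphic forms on GL(2)*, Amer. J. Math. **105** (1983).

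[Fæ] J. Færgeman, *Motivic realization of rigid G-local systems on curves and tamely ramified geometric Langlands*, preprint, 2024.

[FGV] E. Frenkel, D. Gaitsgory and K. Vilonen, *On the geometric Langlands conjecture*, J. Amer. Math. Soc. **15** (2002).

[FR] J. Færgeman and S. Raskin, *Non-vanishing of geometric Whittaker coefficients for reductive groups*, arXiv:2207.02955.

[FV] L. Fu and C. Vial, *Cubic fourfolds, Kuznetsov components and Chow motives*, Doc. Math. **28** (2023).

[Ga04] D. Gaitsgory, *On a vanishing conjecture appearing in the geometric Langlands correspondence*, Ann. of Math. **160** (2004).

[Ga15] D. Gaitsgory, *Outline of the proof of the geometric Langlands conjecture for GL₂*, Astérisque **370** (2015).

[Gi] V. Ginzburg, *The global nilpotent variety is Lagrangian*, Duke Math. J. **109** (2001).

[GLC] D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. Færgeman, D. Gaitsgory, K. Lin, S. Raskin and N. Rozenblyum, *Proof of the geometric Langlands conjecture I–V*, preprints, 2024.

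[Ji] F. Jin, *Borel–Moore motivic homology and weight structure on mixed motives*, Math. Z. **283** (2016).

[La] G. Laumon, *Correspondance de Langlands géométrique pour les corps de fonctions*, Duke Math. J. **54** (1987).

[Ma] E. Markman, *Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces*, J. Reine Angew. Math. **544** (2002).

[MSY] D. Maulik, J. Shen and Q. Yin, *On the Orlov conjecture for hyper-Kähler varieties via hyperholomorphic bundles*, arXiv:2601.20289.

[MV] I. Mirković and K. Vilonen, *Geometric Langlands duality and representations of algebraic groups over commutative rings*, Ann. of Math. **166** (2007).

[Ne] A. Neeman, *The chromatic tower for D(R)*, Topology **31** (1992).

[Or] D. Orlov, *Derived categories of coherent sheaves and motives*, Russian Math. Surveys **60** (2005).

[RS] T. Richarz and J. Scholbach, *The motivic Satake equivalence*, Math. Ann. **380** (2021).

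[Sa] M. Saito, *Mixed Hodge modules*, Publ. Res. Inst. Math. Sci. **26** (1990).

[Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHÉS **80** (1994).

[Vi] E. Vinberg, *On invariants of a set of matrices*, J. Lie Theory **6** (1996).

[Wa] J. Wang, *The moduli stack of G-bundles*, arXiv:1104.4828.
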